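# Computing the Shannon capacity of a graph is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is NP-hard to decide whether the Shannon capacity $\Theta(G)$ of a graph is at least a given integer. From a 3-CNF formula in $n$ variables we construct, in polynomial time, a graph $G$ and an integer $k$ such that $\Theta(G)=k$ if the formula is satisfiable and $\Theta(G)\le k-4^{-n}$ otherwise. Like a bound of Hu, Tamo and Shayevitz, the upper bound combines a covering argument with a rank argument over a finite field. The same reduction applies to every graph parameter between the independence number and the binary fractional Haemers bound. It also shows that deciding whether the Lovász bound is tight is NP-hard.

## 1. Introduction

The Shannon capacity [19] of a graph $G$ is
$$\Theta(G)=\sup_{i\ge1}\alpha(G^{\boxtimes i})^{1/i}.$$
Here $\alpha$ is the independence number. The strong power $G^{\boxtimes i}$ has vertex set $V(G)^i$, and two distinct tuples are adjacent if they are equal or adjacent in every coordinate.

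The computational complexity of $\Theta$ is a long-standing problem. Alon and Lubetzky [1, Section 4] pointed out in 2006 that it was not even known to be NP-hard. They also asked whether the problem of comparing $\Theta(G)$ with a given value is decidable. To our knowledge both questions have remained open (see [14] for a recent mention of the second). We settle the first.

### Previous results

Alon and Lubetzky [1] proved that no fixed number of powers approximates the capacity. For every fixed $j$ there are graphs $G=(V,E)$ with $\alpha(G^{\boxtimes i})^{1/i}=O(\log|V|)$ for all $i<j$, but $\Theta(G)\ge |V|^{1/j}$. This rules out one family of algorithms.

Several bounds on $\Theta$ are NP-hard to compute. These include the independence number and the clique cover number $\overline\chi$ (Karp [15]), the fractional clique cover number (Grötschel, Lovász and Schrijver [9]), and Haemers' minimum rank [11] over a finite field (Peeters [17]). These results do not imply hardness of $\Theta$. For instance, the Lovász number [16] satisfies $\alpha\le\Theta\le\vartheta\le\overline\chi$, yet it can be computed to within $2^{-b}$ in time polynomial in $|V|$ and $b$ [9].

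### New results

Throughout, $\mathbb F=\mathbb F_2$. A *$d$-fit* of $G$ is a matrix $M$ over $\mathbb F$, made of $d\times d$ blocks $M_{uv}$ for $u,v\in V(G)$, such that

- $M_{vv}=I_d$ for every $v$;
- $M_{uv}=0$ whenever $u$ and $v$ are distinct and nonadjacent.

The *fractional Haemers bound* $\mathcal H_f(G)$ is the infimum of $\operatorname{rank}(M)/d$ over all $d\ge1$ and all $d$-fits $M$. It was introduced by Blasiak [3] and by Shanmugam, Asteris and Dimakis [18], and studied by Bukh and Cox [5].

**Theorem 1.** There is a polynomial-time algorithm that maps a 3-CNF formula $\varphi$ in $n$ variables to a graph $G_\varphi$, an integer $k$, and a cover of $G_\varphi$ by $k$ cliques, with the following properties.

1. If $\varphi$ is satisfiable, then $\alpha(G_\varphi)=\Theta(G_\varphi)=\mathcal H_f(G_\varphi)=k$.
2. If $\varphi$ is unsatisfiable, then $\Theta(G_\varphi)\le\mathcal H_f(G_\varphi)\le k-4^{-n}$.

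**Corollary 2.** Let $f=\Theta$, or more generally let $f$ be any graph parameter with $\alpha\le f\le\mathcal H_f$. The following problems are NP-hard.

1. Given $G$ and an integer $k$, decide whether $f(G)\ge k$.
2. Given $G$ and a rational number $\rho$ in binary, decide whether $f(G)>\rho$.
3. For any fixed $\varepsilon>0$: given $G$, compute $f(G)$ with additive error at most $2^{-|V(G)|^\varepsilon}$.

In particular, computing the integer part of the Shannon capacity is NP-hard. The corollary also applies to the broadcast rate $\beta$ of index coding on undirected graphs, since $\alpha\le\beta\le\mathcal H_f$ (see [4] and [13, Section 4]).

**Corollary 3.** It is NP-hard to decide whether a given graph satisfies $\Theta(G)=\vartheta(G)$.

### Method and credits

The difficulty is part 2 of Theorem 1, which must control all powers of $G_\varphi$ for every unsatisfiable $\varphi$.

A related bound is that of Hu, Tamo and Shayevitz [13]:
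$$\Theta(G)\le \operatorname{minrk}^*_{\mathbb F}(G):=\min_q\sum_{S\subseteq V(G)}q(S)\operatorname{minrk}_{\mathbb F}(G[S]).$$
Here $q$ ranges over the fractional covers of $V(G)$, and $\operatorname{minrk}_{\mathbb F}$ is the least rank of a 1-fit. Their idea is that a covering argument over the reals and a rank argument over a field can be combined into one bound that is stronger than either. They also note that the combination is realized by a block matrix, so that $\mathcal H_f\le\operatorname{minrk}^*_{\mathbb F}$.

Our proof has a similar combination, with the covering argument a double count on an exponentially large set, that of all parities of a truth assignment. Section 7 explains why some such enlargement is needed. The proof has three steps.

1. A double count of parities refutes any unsatisfiable formula. Parities have degree one over $\mathbb F$, so the count becomes an identity between exponentially large matrices of constant degree (Section 3).
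2. A linearization in the style of Higman [12] makes each row of one factor depend on at most four variables (Section 4).
3. A transfer lemma turns any such identity into a low-rank fit of a polynomial-size graph (Section 5).

The matrices occur only in the analysis. The reduction never computes them.

The graph is a consistency graph of the type used by Feige et al. [8]. The use of all parities was suggested by work on the Hadamard PCP against non-signaling strategies [6, 7]. The grid of row and column sums in Section 5 was suggested by the Bacon–Shor code [2]. The proof of Theorem 1 is self-contained.

## 2. Preliminaries and the reduction

We include the proof of the following known fact [3, 5, 18].

**Lemma 4.** Every graph satisfies $\alpha(G)\le\Theta(G)\le\mathcal H_f(G)\le\overline\chi(G)$.

*Proof.* The first inequality is immediate.

Let $M$ be a $d$-fit and let $J$ be an independent set in $G^{\boxtimes i}$. The block of $M^{\otimes i}$ indexed by tuples $\mathbf u,\mathbf v$ is $M_{u_1v_1}\otimes\dots\otimes M_{u_iv_i}$. Two distinct tuples in $J$ are distinct and nonadjacent in some coordinate. Hence the submatrix indexed by $J$ is an identity matrix of order $|J|d^i$. Thus $|J|d^i\le\operatorname{rank}(M)^i$, which gives the second inequality.

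Finally, given a partition into $k$ cliques, put $M_{uv}=1$ if $u,v$ lie in the same part and $M_{uv}=0$ otherwise. This is a 1-fit of rank at most $k$. ∎

**Functions on the cube.** We identify truth assignments with points of $\mathbb F^n$. For $S\subseteq[n]$ write $x^S=\prod_{i\in S}x_i$, with $x^\emptyset=1$. Every matrix-valued function on $\mathbb F^n$ has a unique expansion $\sum_Sx^SF_S$ with constant matrices $F_S$. Its *degree* is the largest $|S|$ with $F_S\neq0$. The degree of a product is at most the sum of the degrees.

A function is *$A$-local* if it depends only on the variables in $A$. Its expansion then involves only sets $S\subseteq A$, and it can be evaluated at any partial assignment whose domain contains $A$. We keep minus signs in formulas over $\mathbb F$ to make cancellations visible.

**Formulas.** Let $\varphi$ have variables $x_1,\dots,x_n$, where $n\ge 1$. We assume, as usual, that each clause consists of one, two or three literals on distinct variables. For a clause $C$, let $\nu_C(x)\in\mathbb F$ be $1$ if $x$ violates $C$ and $0$ otherwise.

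A partial assignment $\sigma\in\mathbb F^S$ is *admissible* if it satisfies every clause whose variables all lie in $S$. Restrictions of admissible assignments are admissible.

**The graph.** Put
$$\mathcal A=\{A\subseteq[n]:|A|\le12\},\qquad m=|\mathcal A|,\qquad k=m^2 .$$
Note that $\emptyset\in\mathcal A$. The vertices of $G_\varphi$ are the triples
$$(A,B,\sigma)\quad\text{with }A,B\in\mathcal A\text{ and }\sigma\in\mathbb F^{A\cup B}\text{ admissible}.$$
Two vertices are adjacent if their assignments disagree on some variable on which both are defined.

The graph has $O(n^{24})$ vertices and can be built in polynomial time. For each ordered pair $(A,B)$, the vertices $(A,B,\sigma)$ form a clique, possibly empty. These $k$ cliques cover the graph.

If $x$ satisfies $\varphi$, then the $k$ vertices $(A,B,x|_{A\cup B})$ form an independent set. Together with Lemma 4, this proves part 1 of Theorem 1.

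## 3. A double count of constant degree

The idea is as follows. Fix $x\in\mathbb F^n$ and count the pairs $(y,a)\in\mathbb F^n\times\mathbb F^n$ with $y\cdot(x-a)=1$.

The pairs with $y\ne0$ can be covered by $(2^n-1)2^{n-1}$ two-element sets, each containing exactly one solution. On the other hand, every $a\neq x$ contributes $2^{n-1}$ solutions. If every $a$ violates some clause and $x$ satisfies all clauses, then $x$ differs from every $a$. This gives $2^n2^{n-1}$ solutions, which is too many.

What matters is that each statement "$x\ne a$" is witnessed by the at most three variables of one clause. This lets us express the count in constant degree.

**Lemma 5.** Suppose $\varphi$ is unsatisfiable. Let $K=2^{2n-1}$ and $N=K-2^{n-1}$. There is a function $P:\mathbb F^n\to\mathbb F^{N\times K}$ of degree at most $4$ such that
$$P(x)^{\mathsf T}P(x)=I_K-D(x)\qquad\text{for all }x\in\mathbb F^n,$$
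where $D$ is diagonal and each of its diagonal entries is one of the functions $\nu_C$.

*Proof.* For each $a\in\mathbb F^n$ choose a clause $C_a$ violated by $a$. An assignment $x$ satisfies $C_a$ exactly when it differs from $a$ on some variable of $C_a$. In that case let $i(a,x)$ be the least index of such a variable.

For $y\in\mathbb F^n\setminus\{0\}$, let $j(y)$ be the least index $j$ with $y_j=1$. For any $y\in\mathbb F^n$, write $y_{-i}\in\mathbb F^{n-1}$ for $y$ with coordinate $i$ deleted.

Index the $N$ rows by $(y,b)\in(\mathbb F^n\setminus\{0\})\times\mathbb F^{n-1}$ and the $K$ columns by $(a,z)\in\mathbb F^n\times\mathbb F^{n-1}$. Let the corresponding entry of $P(x)$ be $1$ if the following three conditions hold, and $0$ otherwise:

- (i) $x$ satisfies $C_a$, and $y_{-i(a,x)}=z$;
- (ii) $y\cdot(x-a)=1$;
- (iii) $a_{-j(y)}=b$.

Fix a row and a column. The indicator of (i) depends on at most three variables of $x$. The indicator of (ii) is the affine function $y\cdot(x-a)$. The indicator of (iii) is constant. Hence $P$ has degree at most $4$.

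Now fix $x$.

*Each row contains at most one $1$.* Given $(y,b)$, conditions (ii) and (iii) determine $a$, because $y_{j(y)}=1$. Condition (i) then allows at most one $z$.

*Column $(a,z)$ contains exactly one $1$ if $x$ satisfies $C_a$, and is zero otherwise.* The second case follows from (i). In the first case put $i=i(a,x)$. Since $x_i-a_i=1$, exactly one $y\in\mathbb F^n$ satisfies (i) and (ii). This $y$ is nonzero by (ii), and (iii) determines $b$.

Therefore $P(x)^{\mathsf T}P(x)$ is diagonal, and its entry at $(a,z)$ is $1-\nu_{C_a}(x)$. ∎

## 4. Making the rows local

**Definition.** A *$(d,r)$-certificate* for $\varphi$ is a pair of functions $U:\mathbb F^n\to\mathbb F^{d\times r}$ and $W:\mathbb F^n\to\mathbb F^{r\times d}$ with the following properties.

- (a) $U$ has degree at most $8$.
- (b) Each row of $W$, as a vector-valued function, depends on at most $4$ variables.
- (c) On all of $\mathbb F^n$ we have $UW=I_d+\sum_{A\in\mathcal A}E_A$, where each $E_A$ is $A$-local and vanishes at every admissible assignment in $\mathbb F^A$.

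At a satisfying assignment $x$, property (c) gives $U(x)W(x)=I_d$. So a certificate with $r<d$ refutes $\varphi$.

**Lemma 6.** Every unsatisfiable $\varphi$ has a $(d,r)$-certificate with $r/d\le1-4^{-n}$.

*Proof.* Take $P$ and $D$ from Lemma 5. Let $\mathcal R$ be the family of nonempty subsets of $[n]$ of size at most $4$, and write
$$P(x)=P_\emptyset+\sum_{R\in\mathcal R}x^RP_R .$$
Put $d=K+|\mathcal R|N$ and $r=N+|\mathcal R|N$.

Define $W(x)$ as the linear map that sends $(w,(g_R)_R)\in\mathbb F^K\oplus(\mathbb F^N)^{\mathcal R}$ to $(h_\emptyset,(h_R)_R)\in\mathbb F^N\oplus(\mathbb F^N)^{\mathcal R}$, where
$$h_\emptyset=P_\emptyset w+\sum_{R\in\mathcal R}g_R,\qquad h_R=x^RP_Rw-g_R .$$
The rows that give $h_\emptyset$ are constant, and the rows that give $h_R$ are $R$-local. So (b) holds.

Define $U(x)$ as the linear map that sends $(h_\emptyset,(h_R)_R)$ to $(w',(g'_R)_R)$, where
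$$w'=P(x)^{\mathsf T}\Big(h_\emptyset+\sum_{R\in\mathcal R}h_R\Big),\qquad g'_R=x^RP_Rw'-h_R .$$
Its entries have degree at most $4+4$. So (a) holds.

The output of $W(x)$ satisfies $h_\emptyset+\sum_Rh_R=P(x)w$. Hence the composition $U(x)W(x)$ is given by
$$w'=w-D(x)w,\qquad g'_R=g_R-x^RP_RD(x)w .$$
Since $D$ is diagonal, every nonzero entry of $UW-I_d$ has the form $x^R\nu_C(x)$, where $C$ is a clause and $|R|\le4$ (possibly $R=\emptyset$). Let $A$ be the union of $R$ and the set of variables of $C$. Then $|A|\le 7$, and the entry is $A$-local and vanishes at every admissible assignment in $\mathbb F^A$. Placing each entry in the corresponding matrix $E_A$ gives (c).

Finally, $d-r=2^{n-1}$ and $d\le(1+|\mathcal R|)K\le2^nK=2^{3n-1}$. Thus $(d-r)/d\ge4^{-n}$. ∎

## 5. The transfer lemma

A row of $U$ or a column of $W$ may involve all $n$ variables, whereas a vertex of $G_\varphi$ specifies at most $24$ of them. The next lemma shows that the saving of $d-r$ dimensions nevertheless passes to the graph.

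**Lemma 7.** If $\varphi$ has a $(d,r)$-certificate, then $G_\varphi$ has a $d$-fit of rank at most $(k-1)d+r$.

*Proof.* Throughout, $A$ and $B$ range over $\mathcal A$, and $j$ ranges over $[r]$.

**Step 1: splitting the identity into local pieces.**

Let $W_j$ be row $j$ of $W$. By (b), it is $R_j$-local for some set $R_j$ with $|R_j|\le4$. Expand column $j$ of $U$ into monomials, and assign the term with monomial $x^S$ to the set $S\cup R_j$. This set belongs to $\mathcal A$ by (a). In this way column $j$ is written as $\sum_AU_{jA}$, where the column vector $U_{jA}$ is $A$-local and is zero unless $R_j\subseteq A$.

Define the $A$-local $d\times d$ matrix function
$$F_A=\sum_{j:\,R_j\subseteq A}U_{jA}W_j-E_A .$$
Since $E_A$ vanishes at admissible assignments,
$$F_A(\xi)=\sum_{j:\,R_j\subseteq A}U_{jA}(\xi)W_j(\xi)\qquad\text{for every admissible }\xi\in\mathbb F^A. \tag{1}$$

Expand $F_A(x)=\sum_{B\subseteq A}x^BF_{AB}$ with constant matrices $F_{AB}$. By (c), $\sum_AF_A(x)=I_d$ for every $x\in\mathbb F^n$. Comparing coefficients gives
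$$\sum_{A:\,A\supseteq B}F_{AB}=\begin{cases}I_d&\text{if }B=\emptyset,\\0&\text{otherwise.}\end{cases}\tag{2}$$

**Step 2: the fit.**

For $B\subseteq A$, $\xi\in\mathbb F^A$ and $\eta\in\mathbb F^B$, put
$$L_{AB}(\xi,\eta)=\sum_{j:\,R_j=B}U_{jA}(\xi)\big(W_j(\eta)-W_j(\xi)\big)+\big(\xi^B-\eta^B\big)F_{AB}. \tag{3}$$
For $B\not\subseteq A$, put $L_{AB}=0$. In both cases, $L_{AB}(\xi,\eta)=0$ whenever $\xi$ and $\eta$ agree on $A\cap B$.

For vertices $u=(A,B,\sigma)$ and $v=(A',B',\sigma')$, define
$$M_{uv}=\delta_{AA'}\,\delta_{BB'}\,I_d+L_{AB'}\big(\sigma|_A,\ \sigma'|_{B'}\big),$$
where $\delta$ is the Kronecker delta. Note that the last term uses the first set of $u$ and the second set of $v$.

If $u$ and $v$ are equal or nonadjacent, then $\sigma$ and $\sigma'$ agree wherever both are defined, so the last term vanishes. This gives $M_{vv}=I_d$. If $u$ and $v$ are distinct and nonadjacent, then also $(A,B)\ne(A',B')$, so $M_{uv}=0$. Thus $M$ is a $d$-fit.

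**Step 3: restricting the bilinear form.**

We bound the rank of the bilinear form $pMq=\sum_{u,v}p_uM_{uv}q_v$. Here each $p_u$ is a row vector and each $q_v$ is a column vector, both of length $d$.

Define the sums over cliques
$$p_{AB}=\sum_\sigma p_{(A,B,\sigma)},\qquad q_{AB}=\sum_\sigma q_{(A,B,\sigma)}.$$
For $\xi\in\mathbb F^A$ and $\eta\in\mathbb F^B$, define the marginals
$$\hat p_A(\xi)=\sum_B\ \sum_{\sigma:\,\sigma|_A=\xi}p_{(A,B,\sigma)},\qquad \hat q_B(\eta)=\sum_A\ \sum_{\sigma:\,\sigma|_B=\eta}q_{(A,B,\sigma)} .$$
All these sums run over vertices of $G_\varphi$, and empty sums are zero. In particular, $\hat p_A(\xi)=0$ unless $\xi$ is admissible. By the definition of $M$,
$$pMq=\sum_{A,B}p_{AB}\,q_{AB}+\Lambda(p,q), \tag{4}$$
where
$$\Lambda(p,q)=\sum_A\sum_{B\subseteq A}\ \sum_{\xi\in\mathbb F^A}\sum_{\eta\in\mathbb F^B}\hat p_A(\xi)\,L_{AB}(\xi,\eta)\,\hat q_B(\eta).$$

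Let $X$ be the space of all $p$ for which $\sum_Bp_{AB}$ does not depend on $A$, and call the common value $s=s(p)$. Let $Y$ be the space of all $q$ for which $\sum_Aq_{AB}$ does not depend on $B$, and call the common value $t=t(q)$. Each space is defined by $m-1$ vector equations, so
$$\operatorname{codim}X\le(m-1)d,\qquad\operatorname{codim}Y\le(m-1)d. \tag{5}$$

From now on let $p\in X$ and $q\in Y$. Then
$$\sum_\xi\hat p_A(\xi)=s\ \text{ for every }A,\qquad\sum_\eta\hat q_B(\eta)=t\ \text{ for every }B. \tag{6}$$

**Step 4: evaluating $\Lambda$ on $X\times Y$.**

Expanding (3) gives four kinds of terms. We compute the contribution of each to $\Lambda(p,q)$.

The terms $U_{jA}(\xi)W_j(\eta)$ contribute $\sum_{j=1}^r\lambda_j(p)\mu_j(q)$, where $\lambda_j$ and $\mu_j$ are the scalar linear forms
$$\lambda_j(p)=\sum_{A\supseteq R_j}\sum_\xi\hat p_A(\xi)U_{jA}(\xi),\qquad \mu_j(q)=\sum_\eta W_j(\eta)\,\hat q_{R_j}(\eta).$$

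The terms $-U_{jA}(\xi)W_j(\xi)$ do not involve $\eta$. Sum over $\eta$ using (6). Only admissible $\xi$ contribute, so (1) applies. The contribution is
$$-\sum_A\sum_\xi\hat p_A(\xi)\Big(\sum_{j:\,R_j\subseteq A}U_{jA}(\xi)W_j(\xi)\Big)t=-\sum_A\sum_\xi\hat p_A(\xi)F_A(\xi)\,t .$$

The terms $\xi^BF_{AB}$ also do not involve $\eta$. By (6) they contribute
$$\sum_A\sum_\xi\hat p_A(\xi)\Big(\sum_{B\subseteq A}\xi^BF_{AB}\Big)t=\sum_A\sum_\xi\hat p_A(\xi)F_A(\xi)\,t .$$
This cancels the previous contribution.

The terms $-\eta^BF_{AB}$ do not involve $\xi$. By (6) and (2) they contribute
$$-\sum_Bs\Big(\sum_{A\supseteq B}F_{AB}\Big)\sum_\eta\eta^B\,\hat q_B(\eta)=-st .$$

Altogether,
$$\Lambda(p,q)=\sum_{j=1}^r\lambda_j(p)\mu_j(q)-st. \tag{7}$$

**Step 5: counting the rank.**

On $X\times Y$ we have
$$\sum_{A,B}p_{AB}\,q_{AB}-st=\sum_{A\ne\emptyset}\sum_{B\neq\emptyset}(p_{AB}-p_{\emptyset B})(q_{AB}-q_{A\emptyset}). \tag{8}$$
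To see this, extend the sum on the right to all $A$ and $B$, which adds only zero terms. Then expand the product. By the definitions of $s$ and $t$, each of
$$\sum_{A,B}p_{AB}\,q_{A\emptyset},\qquad\sum_{A,B}p_{\emptyset B}\,q_{AB},\qquad\sum_{A,B}p_{\emptyset B}\,q_{A\emptyset}$$
equals $st$. They occur with signs $-,-,+$, which proves (8).

Combining (4), (7) and (8), for $p\in X$ and $q\in Y$ we obtain
$$pMq=\sum_{A\ne\emptyset}\sum_{B\ne\emptyset}(p_{AB}-p_{\emptyset B})(q_{AB}-q_{A\emptyset})+\sum_{j=1}^r\lambda_j(p)\mu_j(q).$$
The first sum consists of $(m-1)^2$ bilinear forms of rank at most $d$. The second consists of $r$ forms of rank at most $1$. So the restriction of the form to $X\times Y$ has rank at most $(m-1)^2d+r$.

Restricting one argument of a bilinear form to a subspace of codimension $c$ lowers the rank by at most $c$. Hence, by (5),
$$\operatorname{rank}M\le(m-1)^2d+r+2(m-1)d=(m^2-1)d+r .$$
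Since $k=m^2$, this proves the lemma. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** The construction and part 1 are in Section 2. If $\varphi$ is unsatisfiable, then Lemmas 4, 6 and 7 give
$$\Theta(G_\varphi)\le\mathcal H_f(G_\varphi)\le\frac{(k-1)d+r}{d}\le k-4^{-n}. \qquad ∎$$

**Proof of Corollary 2.** By Theorem 1, $f(G_\varphi)=k$ if $\varphi$ is satisfiable, and $f(G_\varphi)\le k-4^{-n}$ otherwise. This gives many-one reductions from 3SAT to problems 1 and 2. For problem 2 take $\rho=k-4^{-n}$, which has polynomial bit length.

For problem 3, form $G'$ by adding $\ell=(2n+2)^{\lceil1/\varepsilon\rceil}$ isolated vertices to $G_\varphi$. If $\varphi$ is satisfiable, then $f(G')\ge\alpha(G')=k+\ell$. Otherwise, let $M$ be the $d$-fit given by Lemmas 6 and 7. Then $M\oplus I_{\ell d}$ is a $d$-fit of $G'$, so $f(G')\le k+\ell-4^{-n}$. The permitted error is at most $2^{-(2n+2)}=4^{-n}/4$, so an approximation distinguishes the two cases. ∎

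**Proof of Corollary 3.** Haemers [10] gave a graph $G_0$, the complement of the Schläfli graph, with $\Theta(G_0)\le7<9=\vartheta(G_0)$.

Given $\varphi$, put $\gamma=4^{-n}$. Compute in polynomial time [9] a rational number $\tau$ with $|\tau-\vartheta(G_\varphi)|\le\gamma/4$. Output $G_0$ if $\tau<k-\gamma/2$, and output $G_\varphi$ otherwise.

Suppose $\varphi$ is satisfiable. Since $\alpha\le\Theta\le\vartheta\le\overline\chi$, we have $\Theta(G_\varphi)=\vartheta(G_\varphi)=k$. So the output is $G_\varphi$, and it satisfies $\Theta=\vartheta$.

Suppose $\varphi$ is unsatisfiable. Then either the output is $G_0$, or it is $G_\varphi$ and
$$\vartheta(G_\varphi)\ge k-\tfrac34\gamma>k-\gamma\ge\Theta(G_\varphi).$$
In both cases the output satisfies $\Theta<\vartheta$. ∎

## 7. Concluding remarks

**Why large certificates are needed.** The statement $\operatorname{minrk}^*_{\mathbb F}(G)<k$ always has a polynomial-size proof when it is true. Indeed, the covering program has an optimal basic solution supported on at most $|V(G)|$ sets, with weights of polynomial bit length, and one can list a 1-fit for each of these sets. So $\operatorname{minrk}^*_{\mathbb F}$ cannot replace $\mathcal H_f$ in Theorem 1 unless NP = coNP. For the same reason, the block size $d$ cannot be made polynomial unless NP = coNP.

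**What remains open.** Our gap is exponentially small. We do not prove hardness of approximating $\Theta$ within a constant factor, or within an inverse-polynomial additive error. By Lemma 7, the latter would follow if every unsatisfiable formula had a certificate, of any size, with $r/d\le1-1/\operatorname{poly}(n)$. The decidability question of Alon and Lubetzky also remains open.
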